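\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Partial Data at Critical Regularity]{Calder\'on Problems with Partial Data on Surfaces at Critical Regularity}
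\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable smooth surface with non-empty boundary, and let $g$ be a measurable metric on $M$ which is bounded above and below by smooth metrics. Every Hermitian vector bundle over $M$ is isomorphic to some $M\times\C^m$. A unitary connection can therefore be written $\nabla=d+A$, where $A$ is a $1$-form with values in the skew-Hermitian matrices. Given a matrix valued function $V$, we study the operator and the form
\[
L=\nabla^*\nabla+V,\qquad \q(u,v)=\int_M\big(\cjg\nabla u,\nabla v\cjd+\cjg Vu,v\cjd\big)\,dv_g .
\]
For $m=1$ and $A=iX$ this is the magnetic Schr\"odinger operator.

We call $(A,V)$ \emph{admissible} if $A\in L^2$ and $V=V_++V_0$, where $V_+\in L^1$ is Hermitian and non-negative, and $V_0$ is a complex matrix in the Kato class:
\begin{equation}\label{kato}
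\lim_{r\to0}\ \sup_{x\in M}\int_{d(x,y)<r}|\log d(x,y)|\,|V_0(y)|\,dv_g(y)=0 .
\end{equation}
The inequality $ab\le a\log(1+a)+e^b$ shows that \eqref{kato} holds for all $V_0\in L\log L$, and so for all $V_0\in L^p$ with $p>1$. The energy space is
\[
\HH=\{u\in L^2\cap W^{1,1}(M;\C^m)\mid \nabla u\in L^2,\ V_+^{1/2}u\in L^2\},
\]
and $\HH_0$ consists of its elements with zero trace. We write $Lu=0$ if $\q(u,\cdot)$ vanishes on $\HH_0$. For a non-empty open set $\Sigma\subset\pl M$, the partial Cauchy data are
\[
\mathcal C_{L,\Sigma}=\{(u|_\Sigma,\nabla_\nu u\,ds|_\Sigma)\mid u\in\HH,\ Lu=0,\ \supp(u|_{\pl M})\subset\Sigma\}.
\]
Here $\nabla_\nu u\,ds$ is the distribution $\varphi|_{\pl M}\mapsto\q(u,\varphi)$, for smooth $\varphi\in\HH$. These data are unchanged by conformal maps and unitary gauge transformations which are the identity on $\Sigma$. The inverse problem asks whether there is any other ambiguity.

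On a known surface with $m=1$ and $A=0$, uniqueness from an arbitrary $\Sigma$ was proved by Imanuvilov--Uhlmann--Yamamoto \cite{IUY1} in the plane and by Guillarmou--Tzou \cite{GT1} in general, building on Bukhgeim \cite{Bu}. In the plane the regularity was lowered to $V\in W^{1,p}$, $p>2$, in \cite{IY1}. First order terms were treated with partial data on planar domains in \cite{IUY2} and, for systems, in \cite{IY2}. Connections on a known surface were recovered from full data in \cite{GT2} for $m=1$ and in \cite{AGTU} for all $m$. Our starting point is the theorem of Tzou \cite{Tz}. It recovers $A\in W^{3,p}$ and $V\in W^{2,p}$, $p$ large, from partial data when $m=1$ and the surface is known.

An unknown surface was recovered by Lassas--Uhlmann \cite{LU} when $A=V=0$. C\^arstea--Liimatainen--Tzou \cite{CLT} recovered it together with a smooth scalar potential from full data. For rough scalar potentials and full data in the plane, the range $V\in L^p$, $p>4/3$, of \cite{BTW} was recently extended to $p>1$ by C\^arstea--Wang \cite{CW} and by Feizmohammadi \cite{Fe}. In dimensions three and higher, the preprint \cite{OA} treats smooth metrics and smooth rank two connections with data on one boundary patch.

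Let $(M_j,g_j,A_j,V_j)$, $j=1,2$, be two sets of data with the same rank $m$. Suppose that a non-empty open subset $\Sigma$ of $\pl M_1$ is identified by a diffeomorphism with an open subset of $\pl M_2$. Our main result is the following.

\begin{theorem}\label{main}
Let $(A_j,V_j)$ be admissible and assume $\mathcal C_{L_1,\Sigma}=\mathcal C_{L_2,\Sigma}$. Then there are a quasiconformal homeomorphism $F:M_1\to M_2$, a measurable function $\lambda>0$ and a map $\Theta\in H^1(M_1;U(m))$ such that $F|_\Sigma=\mathrm{Id}$, $\Theta|_\Sigma=I$ and
\begin{equation}\label{equiv}
F^*g_2=\lambda g_1,\qquad A_1=\Theta^{-1}(F^*A_2)\Theta+\Theta^{-1}d\Theta,\qquad V_1=\lambda\,\Theta^{-1}(V_2\circ F)\Theta
\end{equation}
almost everywhere. If $(M_1,g_1)=(M_2,g_2)$ and $\Sigma$ is identified by the identity, then $F=\mathrm{Id}$.
\end{theorem}

For smooth metrics $F$ is a conformal diffeomorphism. Compared with \cite{Tz}, the rank is arbitrary, the surface and its topology are unknown, and no derivative of any coefficient is needed. To our knowledge the theorem is new even for full data on the disc with $m=1$ and $A=0$, where it gives the endpoint $L\log L$ of \cite{CW,Fe}.

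The classes $L^2$ and $L\log L$ are optimal in their scales. For $m=1$ the last condition in the definition of $\HH$ is equivalent to $|V|^{1/2}u\in L^2$. In that form the definitions above also apply to the following examples.

\begin{theorem}\label{sharp}
Let $M_1=M_2$ be the Euclidean unit disc, $m=1$ and $\Sigma=\pl M_1$. Theorem \ref{main} fails

(i) for some $A_1=A_2\in L^{2,\infty}\subset\bigcap_{p<2}L^p$ and smooth $V_1,V_2$;

(ii) for $A_1=A_2=0$ and some real $V_1,V_2\in\bigcap_{0\le a<1}L\log^aL$.
\end{theorem}

As in \cite{LU}, we attach a known region along $\Sigma$ and work with interior sources. Theorem \ref{main} is deduced in Section \ref{sec:end} from the next statement.

\begin{theorem}\label{aux}
Let $N_1,N_2$ be compact connected bordered Riemann surfaces with smooth conformal metrics and admissible coefficients. Assume that their interiors contain a common coordinate disc $U$ on which $A_j=V_j=0$, that $L_j:\HH_0\to\HH_0^*$ has an inverse $G_j$, and that
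\begin{equation}\label{green}
G_1f=G_2f\ \text{ in }U\quad\text{for all }f\in C_c^\infty(U).
\end{equation}
Then \eqref{equiv} holds for a biholomorphism $F:N_1\to N_2$ and a map $\Theta\in H^1(N_1;U(m))$, both equal to the identity on $U$.
\end{theorem}

The proof has three parts. The first is a reduction to a first order system. The system of \cite{GT2,Tz} has the curvature among its coefficients, and for $A\in L^2$ the curvature is only a distribution. We instead divide by a solution, as Brown--Uhlmann \cite{BU} do for the conductivity equation. A \emph{frame} for $L$ on an open set is a matrix valued $\gamma\in H^1_\loc\cap L^\infty_\loc$ with
\begin{equation}\label{frame}
L\gamma=0,\qquad \gamma^{-1}\in L^{30}_\loc,\qquad Z:=(\nabla\gamma)\gamma^{-1}\in L^2_\loc .
\end{equation}
The exponent $30$ is only a convenient choice. A frame turns $Lu=0$ into a Dirac system with $L^2$ coefficients. This is the class studied, for conductivities and full data, in \cite{NRT}. We construct local frames by a continuity argument modelled on that of Uhlenbeck \cite{Uh}.

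The second part determines the surface. The idea of reading the complex structure from the exponential growth of solutions, by means of a Carleman estimate, comes from \cite{IUY2,CLT}. We apply it to solutions with a pole and a zero of high order. The inaccessible boundary is handled by reflection, as in \cite{Tz}.

The third part shows that the data determine quotients of solutions.

\begin{proposition}\label{ratio}
In the setting of Theorem \ref{aux}, let $N_1=N_2=N$ and let $B\Subset U$ be a disc. Every $x\in N^\circ\setminus\bar B$ has a neighbourhood $D$ with the following property. There is a matrix valued $\ff\in C_c^\infty(B)$ such that $\gamma_j=G_j\ff$ is a frame for $L_j$ on $D$, $j=1,2$, and
\[
\gamma_1^{-1}G_1f=\gamma_2^{-1}G_2f\ \text{ in }D\quad\text{for all }f\in C_c^\infty(B).
\]
\end{proposition}

It is classical \cite{BC,BU,Bu} that conjugating a Dirac system by $\diag(e^\Phi,e^{\bar\Phi})$, with $\Phi$ holomorphic, multiplies its off-diagonal coefficients by $e^{\mp2i\im\Phi}$. The new point is the choice of $\Phi$. By Runge's theorem, $\Phi$ can approximate a prescribed function in measure while being uniformly small where it has to be cut off. It may be very large on the exceptional set, but $e^{\mp2i\im\Phi}$ is unimodular, so the coefficients still converge in $L^2$. Equality of the data thus survives small smooth rotations of the off-diagonal coefficients, and we differentiate in the rotation. This replaces stationary phase.

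\section{Local Frames on a Riemann Surface}

The main result of this section is the following.

\begin{proposition}\label{frames}
If $(A,V)$ is admissible, then $L$ has a frame near each interior point.
\end{proposition}

The form $\q$ depends on $g$ and $V$ only through the conformal class and the density $V\,dv_g$. In a holomorphic chart we therefore use the Euclidean metric, and we treat $V$, $Lu$ and sources as densities. We write $D_r=\{|z|<r\}$, $\D=D_1$, $\Delta=4\pl_z\pl_{\bar z}$ and $A=A_zdz+A_{\bar z}d\bar z$. Matrices carry the Hilbert--Schmidt norm, and a subscript $c$ indicates compact support. The Cauchy transform $\pl_{\bar z}^{-1}$ is bounded from $L^{3/2}(\C)$ to $L^6(\C)$. The Beurling transform $S=\pl_z\pl_{\bar z}^{-1}$ is bounded on $L^p(\C)$, $1<p<\infty$, and equals its transpose; see \cite{AIM}.

\subsection{The Energy Space and Reflection}\label{sec:energy}
Since $A$ is skew-Hermitian, $|d|u||\le|\nabla u|$. Hence $\HH\subset L^r\cap W^{1,s}$ for all $r<\infty$ and $s<2$, and the inclusion $\HH\subset L^2$ is compact. The bounded elements of $\HH$ are those of $H^1\cap L^\infty$. They are dense, because $u\min(1,n/|u|)\to u$ in $\HH$. Approximating in $H^1$ by uniformly bounded smooth functions and using dominated convergence, we see that $C_c^\infty(M^\circ)$ is dense in $\HH_0$.

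For $V_0$ supported in $\bar\D$ put
\[
\|V_0\|_\KK=\sup_{x\in\C}\int\log_+\frac4{|x-y|}\,|V_0(y)|\,dy\ \ge\ \|V_0\|_1 .
\]
Schur's test for the Green function of $\D$ gives
\begin{equation}\label{schur}
\int|V_0||v|^2\le\|V_0\|_\KK\|dv\|_2^2,\qquad v\in H^1_0(\D).
\end{equation}
If a disc of radius $r$ is rescaled to $\D$, then $\|V_0\|_\KK\to0$ as $r\to0$ by \eqref{kato}. A partition of unity, with even reflection of $|u|$ at the boundary, gives $\int|V_0||u|^2\le\eps\|\nabla u\|_2^2+C_\eps\|u\|_2^2$ on $\HH$. So $L:\HH_0\to\HH_0^*$ is Fredholm of index zero. Its adjoint has the admissible coefficients $(A,V^*)$.

In a boundary chart onto a half disc, let $R(z)=\bar z$ and extend $A,V$ by pull-back under $R$. The extension is admissible. If $Lu=0$ and $u$ vanishes on the diameter, then the odd extension of $u$ is a solution in the full disc. Indeed, its pairing with a test function $\varphi$ is $\q(u,\varphi-\varphi\circ R)=0$.

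\subsection{A Compensation Lemma}
The next estimate is in the spirit of the commutator bounds of Coifman--Rochberg--Weiss \cite{CRW}.

\begin{lemma}\label{comp}
Let $\Gamma:\bar\D\to GL_n(\C)$ be smooth, with $\mu=\|d\Gamma\,\Gamma^{-1}\|_2$ sufficiently small in terms of $n$. If $w\in H^1(\D;\C^n)$, $\varphi\in H^1(\D)$ and one of them has zero trace, then
\[
\Big|\int_\D\Gamma dw\wedge d\varphi\Big|\le C_n\,\mu\,\|\Gamma dw\|_2\|d\varphi\|_2 .
\]
\end{lemma}

\begin{proof}
Extend the function with zero trace by zero. Extend the other function and $\Gamma$ by the inversion $z\mapsto1/\bar z$. The integral is unchanged, and each norm grows at most by a factor $\sqrt2$.

Let $\beta=d\Gamma\,\Gamma^{-1}$ and $T=\Gamma S\Gamma^{-1}-S$. For $f\in L^{3/2}(\C)$, the function $\psi=\Gamma\pl_{\bar z}^{-1}(\Gamma^{-1}f)\in L^6$ satisfies
\[
\pl_{\bar z}\psi=f+\beta_{\bar z}\psi,\qquad \pl_z\psi=\Gamma S\Gamma^{-1}f+\beta_z\psi .
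\]
By Liouville's theorem $\psi=\pl_{\bar z}^{-1}(f+\beta_{\bar z}\psi)$. Therefore $\|\psi\|_6\le C\|f\|_{3/2}$ and $Tf=S(\beta_{\bar z}\psi)-\beta_z\psi$. So $T$ has norm at most $C\mu$ on $L^{3/2}$. The transpose of $T$ has the same form with $(\Gamma^t)^{-1}$ in place of $\Gamma$, which replaces $\beta$ by $-\beta^t$. Hence the bound holds on $L^3$, and by interpolation on $L^2$.

Write $\Gamma dw=a\,dz+b\,d\bar z$. Then $a=Sb+Tb$ and $\pl_z\varphi=S\pl_{\bar z}\varphi$, so
$\int(a\,\pl_{\bar z}\varphi-b\,\pl_z\varphi)=\int Tb\;\pl_{\bar z}\varphi$.
\end{proof}

\subsection{Proof of Proposition \ref{frames}}\label{sec:model}
Rescale a small disc about the given point to $\D$, and replace the coefficients by zero outside $D_{1/4}$. We may then assume
\begin{equation}\label{small}
\|A\|_2^2+\|V_+\|_1+\|V_0\|_\KK\le\eps^2
\end{equation}
with $\eps$ as small as we like. By \eqref{schur}, $\q$ is coercive on $\HH_0(\D)$. Mollification preserves \eqref{small}, so we first consider smooth coefficients supported in $D_{1/2}$. Let $\gamma$ be the matrix solution of $L\gamma=0$ with $\gamma=I$ on $\pl\D$. In this subsection all constants depend only on $m$.

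Every smooth solution $u$ satisfies Kato's inequality $\Delta|u|\ge-|V_0||u|$. On any disc in $\D$, therefore, $|u|$ exceeds the Poisson extension of its boundary values by at most $C\eps^2$ times its supremum on that disc. This gives
\begin{equation}\label{mean}
\|\gamma\|_\infty\le C,\qquad |u(y)|\le Cr^{-2}\int_{B(y,r)}|u|\quad\text{if }B(y,r)\subset\D ;
\end{equation}
compare \cite{AS}. For the second bound, let $x$ maximize $(r-|x-y|)^2|u(x)|$ in $B(y,r)$ and put $\rho=(r-|x-y|)/2$. Then $|u|\le4|u(x)|$ on $B(x,\rho)$, so $|u(x)|$ is at most twice the mean of $|u|$ on $B(x,\rho)$. Now use $r^2|u(y)|\le4\rho^2|u(x)|$.

\begin{lemma}\label{apriori}
There is $\delta>0$ with the following property. If $\eps\le\delta$, $\gamma$ is invertible on $\bar\D$, and $Y=d\gamma\,\gamma^{-1}$ satisfies $\|Y\|_2\le\delta$, then $\|Y\|_2+\|\gamma^{-1}-I\|_{30}\le C\eps$.
\end{lemma}

Assume the lemma and take $\eps\le\delta$ with $C\eps\le\delta/2$. Let $\gamma_t$ correspond to $(tA,tV)$ for $0\le t\le1$. It depends continuously on $t$ in $C^1(\bar\D)$. The set of $t$ for which the hypotheses of the lemma hold contains $0$, and it is open by the lemma. It is also closed. Indeed, at a limit point Fatou's lemma gives $\gamma_t^{-1}\in L^{30}$, whereas a Lipschitz matrix which is singular at $x_0$ has an inverse of size at least $c|x-x_0|^{-1}$. So the conclusion of the lemma holds at $t=1$.

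Now let $\gamma_n$ be the solutions for a sequence of mollifications. They are bounded in $H^1\cap L^\infty$. Along a subsequence, $\gamma_n\to\gamma$ weakly in $H^1$ and almost everywhere, and $Y_n\to Y$ weakly in $L^2$. The mollified coefficients converge in $L^2$ and $L^1$ respectively, so $L\gamma=0$. Also $d\gamma=Y\gamma$, and Fatou's lemma bounds $\gamma^{-1}$. Thus $\gamma$ is a frame on $\D$ with $Z=Y+A$ and
\begin{equation}\label{model}
\|Y\|_2+\|\gamma^{-1}-I\|_{30}\le C\eps .
\end{equation}
On $D_{1/4}$ it is a frame for the original operator. It remains to prove the lemma.

\begin{proof}[Proof of Lemma \ref{apriori}]
Split $Z=Y+A$ into its Hermitian part $Z_h$ and its skew-Hermitian part $Z_s$.

\emph{Step 1: the Hermitian part.} The equation $L\gamma=0$ gives $\dv\tr Z+\tr(Z\cdot Z)=\tr V$. We have $\re\tr(Z\cdot Z)=|Z_h|^2-|Z_s|^2$, and $\int_{\pl\D}\tr Z(\nu)=\q(\gamma,\gamma)$ because $\gamma=I$ on $\pl\D$. Integrating and using \eqref{mean},
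\begin{equation}\label{herm}
\|Z_h\|_2^2-\|Z_s\|_2^2=\re\int\tr V-\re\q(\gamma,\gamma)\le C\|V\|_1\le C\eps^2 .
\end{equation}

\emph{Step 2: the source of the current.} The form $J=\gamma^*Z_s\gamma=\frac12(\gamma^*\nabla\gamma-(\nabla\gamma)^*\gamma)$ satisfies $\dv J=\frac12\gamma^*(V_0-V_0^*)\gamma$. Let $J_0$ be the differential of the logarithmic potential of $\dv J$, so that $\dv(J-J_0)=0$. Put $Z_0=(\gamma^*)^{-1}J_0\gamma^{-1}$. Then
\[
|Z_0(x)|\le\int\frac{H(x,y)}{|x-y|}|V_0(y)|\,dy,\qquad H(x,y)=|\gamma(y)\gamma(x)^{-1}|^2 .
\]
We claim that
\begin{equation}\label{Hbound}
\int_{\D\cap B(y,r)}H(x,y)^4\,dx\le Cr^2\qquad\text{for }|y|\le\tfrac12,\ r>0 .
\end{equation}
Let $W=B(y,r)$ if $r\le\frac12$, and $W=\D$ otherwise. Write $u_W$ for the mean of $u$ on $W$, and $\|\cdot\|_*$ for the $L^8$ norm with respect to normalized measure on $W$. If $|du|\le|Y||u|$, the Sobolev--Poincar\'e inequality gives $\|u-u_W\|_*\le C\delta\|u\|_*$, hence $\|u-u_W\|_*\le C\delta|u_W|$.

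Applied to $\gamma e$, $e\in\C^m$, this shows that $\gamma_W$ is invertible. It also applies to $\tilde\gamma=\gamma\gamma_W^{-1}$, which has mean $I$, and to $\tilde\gamma^{-1}$, whose mean we call $\Lambda$. By Chebyshev's inequality there is a point where both $|\tilde\gamma-I|\le\frac12$ and $|\tilde\gamma^{-1}-\Lambda|\le\frac12|\Lambda|$. Hence $|\Lambda|\le C$ and $\|\tilde\gamma^{\pm1}\|_*\le C$. Since $\tilde\gamma$ is a solution, \eqref{mean} gives $|\tilde\gamma(y)|\le C$. Now $H(x,y)\le|\tilde\gamma(y)|^2|\tilde\gamma(x)^{-1}|^2$ proves \eqref{Hbound}.

Let $y,y'\in D_{1/2}$. Consider the set of $x\in\D$ with $r/2<|x-y|\le r$ and $|x-y|\le|x-y'|$. There $s/2\le|x-y'|\le2s$, where $s=\max(r,|y-y'|)$. By \eqref{Hbound} and H\"older's inequality, this set contributes at most $C(r/s)^{1/2}$ to the integral below. Summing over dyadic $r\le2$ and exchanging $y$ with $y'$, we get
\[
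\int_\D\frac{H(x,y)H(x,y')}{|x-y||x-y'|}\,dx\le C\log\frac4{|y-y'|}.
\]
Therefore $\|Z_0\|_2^2\le C\|V_0\|_\KK\|V_0\|_1\le C\eps^4$.

\emph{Step 3: the skew-Hermitian part.} Let $\Pi$ be the orthogonal projection of $L^2$ forms onto $dH_0^1(\D)$, acting entrywise. Its kernel is $*dH^1(\D)$. Since $*(J-J_0)$ is exact, Lemma \ref{comp} with $\Gamma:w\mapsto(\gamma^*)^{-1}w\gamma^{-1}$ gives
\[
\|\Pi(Z_s-Z_0)\|_2\le C\|Y\|_2\|Z_s-Z_0\|_2 .
\]
The same lemma with $\Gamma:w\mapsto w\gamma^{-1}$ and $w=\gamma-I$ gives $\|(1-\Pi)Y\|_2\le C\|Y\|_2^2$. In both cases $|d\Gamma\,\Gamma^{-1}|\le C|Y|$. Since $Z_s=A+\frac12(Y-Y^*)$, we obtain $\|Z_s\|_2\le C(\eps+\|Y\|_2^2)$.

With \eqref{herm} this yields $\|Y\|_2\le C(\eps+\|Y\|_2^2)$, so $\|Y\|_2\le C\eps$ if $\delta$ is small. Finally
\[
\|\gamma^{-1}-I\|_{30}\le C\|d(\gamma^{-1})\|_{15/8}\le C\|Y\|_2\|\gamma^{-1}\|_{30},
\]
which gives the remaining bound.
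\end{proof}

\subsection{Reduction to a First Order System}
Let $\gamma$ be any frame and $Y=Z-A$. On almost every coordinate line, $\gamma$ solves a linear differential equation with integrable coefficients. It follows that $d(\gamma^{-1})=-\gamma^{-1}Y\in L^{15/8}_\loc$. Put
\[
\nabla^\gamma u=\gamma\,d(\gamma^{-1}u)=\nabla u-Zu .
\]
Let $w\in H^1_\loc\cap L^\infty_\loc$ and $\omega=\gamma\,dw$. Test the equation for the $k$-th column of $\gamma$ against $\bar w_k\varphi$, and sum over $k$. This gives $\q(\gamma w,\varphi)=\int(\cjg\omega,\nabla\varphi\cjd-\cjg Z\cdot\omega,\varphi\cjd)$, that is,
\begin{equation}\label{factor}
L(\gamma w)=-\dv\omega-(A+Z)\cdot\omega .
\end{equation}
Identify a form $\omega=a\,dz+b\,d\bar z\in W^{1,3/2}_\loc$ with the pair $(a,b)$, and define
\[
P\omega=\begin{pmatrix}P'\omega\\P''\omega\end{pmatrix}
=\begin{pmatrix}\pl_{\bar z}+A_{\bar z}&Z_z\\Z_{\bar z}&\pl_z+A_z\end{pmatrix}\begin{pmatrix}a\\b\end{pmatrix}.
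\]
Note that $\gamma^{-1}\omega\in L^5_\loc\cap W^{1,10/7}_\loc$. A direct computation gives
\begin{equation}\label{sumdiff}
2(P'+P'')\omega=\dv\omega+(A+Z)\cdot\omega,\qquad d(\gamma^{-1}\omega)=\gamma^{-1}(P'-P'')\omega\ d\bar z\wedge dz .
\end{equation}

\begin{lemma}\label{reg}
Let $\gamma$ be a frame on an open set $\Omega$.

(i) If $u\in\HH_\loc(\Omega)$ and $Lu\in L^{3/2}_\loc$, then for $\Omega''\Subset\Omega'\Subset\Omega$,
\[
\|\gamma^{-1}u\|_{W^{1,5}(\Omega'')}+\|\nabla^\gamma u\|_{W^{1,3/2}(\Omega'')}\le C\big(\|Lu\|_{L^{3/2}(\Omega')}+\|u\|_{L^2(\Omega')}+\|\nabla u\|_{L^2(\Omega')}\big).
\]
In particular $\gamma^{-1}u$ is locally of class $C^{3/5}$.

(ii) A matrix solution $\gamma v$ is a frame near $x$ if and only if $v(x)$ is invertible.
\end{lemma}

\begin{proof}
First let $\gamma$ be the frame \eqref{model} on $\D$, and let $u\in\HH_0(\D)$ satisfy $Lu=f\in L^{3/2}$. Consider pairs $(\omega,c)$, where $c\in\C^m$ and $\omega\in W^{1,3/2}(\D)$ has zero tangential trace. The map $(\omega,c)\mapsto(\dv\omega,*d\omega-c)$ is an isomorphism onto $L^{3/2}\times L^{3/2}$, as one sees by solving a Dirichlet and a Neumann problem. For small $\eps$ we can therefore solve
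\[
\dv\omega+(A+Z)\cdot\omega=-f,\qquad *(d\omega-Y\wedge\omega)=c,\qquad \|\omega\|_{W^{1,3/2}}\le C\|f\|_{3/2}.
\]
The second equation says $*d(\gamma^{-1}\omega)=\gamma^{-1}c$. Stokes' theorem gives $(\int\gamma^{-1})c=0$, so $c=0$ by \eqref{model}. Hence $\gamma^{-1}\omega=dw$ with $w\in W^{1,5}_0$. By \eqref{factor} and coercivity, $\gamma w=u$. Since
\begin{equation}\label{cut}
L(\chi u)=\chi Lu-2\,d\chi\cdot\nabla u-(\Delta\chi)u
\end{equation}
for a cutoff $\chi$, part (i) follows for the frames of Section \ref{sec:model}.

For a given frame, (i) implies (ii). If $v(x)$ is invertible, then near $x$ the form in \eqref{frame} associated with $\gamma v$ is $Z+(\gamma\,dv)v^{-1}\gamma^{-1}\in L^2$, so $\gamma v$ is a frame. Conversely, if $\gamma v$ is a frame then $v^{-1}\in L^{30}$, which is impossible for a $C^{3/5}$ matrix that is singular at $x$.

An arbitrary frame is thus locally $\gamma=\gamma^0v$, with $\gamma^0$ from Section \ref{sec:model} and $v^{\pm1}\in W^{1,5}$. Then $w=\gamma^{-1}u=v^{-1}(\gamma^0)^{-1}u$ and $\nabla^\gamma u=\nabla^{\gamma^0}u-(\nabla^{\gamma^0}\gamma)w$. This proves (i) in general.
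\end{proof}

For $u$ as in (i), formulas \eqref{factor} and \eqref{sumdiff} give
\begin{equation}\label{dirac}
P\nabla^\gamma u=-\tfrac14(Lu,Lu).
\end{equation}
If $Lu=0$, $w=\gamma^{-1}u$ and $\nabla^\gamma u=(a,b)$, the first row of \eqref{dirac} reads
\begin{equation}\label{lap}
\Delta w=-4\gamma^{-1}(Z_zb+Z_{\bar z}a)=-2(\gamma^{-1}\nabla\gamma)\cdot dw .
\end{equation}
Conversely, by \eqref{factor} and \eqref{sumdiff}, every $W^{1,3/2}_\loc$ solution of $P\omega=0$ in a disc equals $\nabla^\gamma u$ for a solution of $Lu=0$.

\section{Carleman Estimates and Runge Approximation}

\begin{proposition}\label{carleman}
Each interior point is the centre of a coordinate disc in which
\[
\|\Psi u\|_{3/2}+\|\Psi\nabla u\|_{3/2}\le C\|\Psi Lu\|_{3/2}
\]
for all compactly supported $u\in\HH$ with $Lu\in L^{3/2}$ and all $\Psi$ holomorphic near $\supp u$. The constant is independent of $u$ and $\Psi$.
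\end{proposition}

\begin{proof}
Take a disc carrying a frame, so small that $\mu=\|A\|_2+\|Z\|_2$ is small. Let $\omega=\nabla^\gamma u=(a,b)$. Apply the inequality $\|v\|_6\le C\|\pl_{\bar z}v\|_{3/2}$ to $\Psi a$, $\Psi\bar b$ and $\Psi u$. By \eqref{dirac} and $\pl_{\bar z}u=b+Y_{\bar z}u$,
\[
\|\Psi\omega\|_6\le C\|\Psi Lu\|_{3/2}+C\mu\|\Psi\omega\|_6,\qquad
\|\Psi u\|_6\le C\|\Psi\omega\|_{3/2}+C\mu\|\Psi u\|_6 .
\]
Absorb the last terms and use $\nabla u=\omega+Zu$.
\end{proof}

Unique continuation follows. Suppose that a solution $u$ vanishes near $x_0$ and that $B(x_0,2\rho)$ lies in such a disc. Apply the estimate to $\chi u$, where $\chi=1$ on $B(x_0,\rho)$, with $\Psi=\rho^n(z-x_0)^{-n}$. The right side stays bounded as $n\to\infty$, so $u=0$ in $B(x_0,\rho)$. Hence a solution on a connected open set which vanishes near one point vanishes identically.

\begin{lemma}\label{runge}
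Suppose that $L$ has an inverse $G$ on $N$. Let $B\Subset N^\circ$ be a disc, and let $K$ be a finite union of disjoint closed discs in $N^\circ\setminus\bar B$. Every solution $u$ defined near $K$ is a limit of functions $Gf$, $f\in C_c^\infty(B)$, in the norm $\|u\|_{L^2(K)}+\|\nabla u\|_{L^2(K)}$.
\end{lemma}

\begin{proof}
A functional which is continuous in this norm equals $\q(\cdot,v)$ on $\HH_0$, for some $v\in\HH_0$ solving the adjoint equation off $K$. If it annihilates all $Gf$, then $v=0$ in $B$, hence in $N\setminus K$ by unique continuation. Its value at $u$ is then $\int\cjg L(\chi u),v\cjd=0$, where $\chi$ is a cutoff equal to $1$ near $K$.
\end{proof}

\section{Determination of the Conformal Structure}

In this section we prove the first assertion of Theorem \ref{aux}.

\begin{proposition}\label{conformal}
Under the hypotheses of Theorem \ref{aux} there is a biholomorphism $F:N_1\to N_2$ with $F|_U=\mathrm{Id}$.
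\end{proposition}

For distinct $p,q\in U$, let $\phi_j=\phi_j^{p,q}$ be a real harmonic function on $N_j\setminus\{p,q\}$ such that $\pl_\nu\phi_j=0$ on $\pl N_j$ and $\phi_j-\log|z-p|+\log|z-q|$ is smooth in $U$. It exists because the total charge is zero, and it is unique up to a constant.

\begin{lemma}\label{bipolar}
The function $\phi_1^{p,q}-\phi_2^{p,q}$ is constant in $U$.
\end{lemma}

\subsection{Proof of Lemma \ref{bipolar}}
Take $\chi\in C_c^\infty(U)$ equal to $1$ near $p$, and let
\[
v=\sum_{k=1}^n\big(a_k(z-p)^{-k}+b_k(\bar z-\bar p)^{-k}\big),\qquad a_k,b_k\in\C^m .
\]
Off $p$, the function $-\Delta(\chi v)$ agrees with some $f\in C_c^\infty(U)$. So $u_{j,n}=\chi v-G_jf$ solves $L_ju=0$ off $p$ and has zero trace. By \eqref{green}, $u_{1,n}$ and $u_{2,n}$ restrict to the same harmonic function $u_n$ on $U\setminus\{p\}$.

There are $2nm$ parameters, and $u_n=O(|z-q|^n)$ amounts to $(2n-1)m$ linear conditions. We choose $v\ne0$ satisfying them. For a disc $W\Subset U\setminus\{p,q\}$ put $I_n(W)=\||u_n|+|du_n|\|_{L^{3/2}(W)}$, which is positive. We claim that for any two such discs, any $\eps>0$ and $j=1,2$,
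\begin{equation}\label{growth}
I_n(W')\le C\exp\Big(n\big(\sup_W\phi_j-\inf_{W'}\phi_j+2\eps\big)\Big)I_n(W),
\end{equation}
with $C$ independent of $n$.

Drop the index $j$. By solving a Neumann problem, choose a real $\psi\in C^\infty(N)$ with $|\psi|\le\eps$, $\pl_\nu\psi=0$ and $\Delta\psi>0$ on $N\setminus W$. Let $\varrho$ be the distance to $\{p,q\}$ and set
\[
e_n=\varrho\,e^{n(\phi+\psi)}(|u_n|+|\nabla u_n|).
\]
This function is bounded near $p$ and $q$, and so belongs to $L^{3/2}(N)$.

Fix $x\in N\setminus W$ and a holomorphic chart centred at $x$. Put $h=\re(\psi(0)+2\psi_z(0)z+\psi_{zz}(0)z^2)$. On a small disc $D_r$ we have
\[
c|z|^2\le\psi-h\le C|z|^2,\qquad c>0 .
\]
If $x\in\pl N$, we extend $u_n$ oddly as in Section \ref{sec:energy}, and $\phi,\psi,\varrho$ evenly. The Neumann conditions imply that $\phi$ stays harmonic and that $h$ is even, so the inequalities hold on the full disc.

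On $D_r$ the weight $\varrho\,e^{n(\phi+h)}$ is comparable, uniformly in $n$, to $|\Psi_n|$, where $\Psi_n$ is holomorphic off $\{p,q\}$. Apply Proposition \ref{carleman} to $u_n$ times a cutoff which is supported in $D_r$ and equals $1$ on $D_{r/2}$. If $x\in\{p,q\}$, we also cut off at distance $\rho$ from $x$. For fixed $n$ we have $\Psi_nu_n=O(|z|)$ and $\Psi_ndu_n=O(1)$, so by \eqref{cut} this costs $O(\rho^{1/3})$, and we let $\rho\to0$. For $r'<r/2$ we obtain
\[
\|e_n\|_{L^{3/2}(D_{r'})}\le Ce^{n(Cr'^2-cr^2/4)}\|e_n\|_{L^{3/2}(N)} .
\]
Choose $r'$ so that the exponent is negative, and cover $N\setminus W$ by finitely many such discs. For large $n$ this gives $\|e_n\|_{L^{3/2}(N)}\le2\|e_n\|_{L^{3/2}(W)}$, which implies \eqref{growth}.

Multiply \eqref{growth} for $j=1$ by the same inequality for $j=2$ with $W$ and $W'$ exchanged. Letting $n\to\infty$ and then $\eps\to0$, we find
\[
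\inf_{W'}\phi_1+\inf_W\phi_2\le\sup_W\phi_1+\sup_{W'}\phi_2 .
\]
Shrinking $W,W'$ to points $y,y'$ gives $(\phi_1-\phi_2)(y')\le(\phi_1-\phi_2)(y)$. The two points are arbitrary, so the lemma follows. \qed

\subsection{Proof of Proposition \ref{conformal}}
We recover the surface from an algebra of functions, as Belishev \cite{Be} does for the Laplacian. Let $N_j^D$ be the double of $N_j$, with involution $R_j$ and field of meromorphic functions $\mathcal M_j$. We use two classical facts about compact Riemann surfaces \cite{FK}. A subfield of $\mathcal M_j$ strictly containing $\C$ is the pull-back of the function field of a compact Riemann surface under a branched covering. An isomorphism of function fields over $\C$ is induced by a biholomorphism.

Extend $\phi_j^{p,q}$ evenly. Then $\pl\phi_j^{p,q}$ is a meromorphic form with simple poles exactly at $p,q,R_jp,R_jq$. Fix $p_0\neq q$ in $U$, and for $p\in U\setminus\{p_0,q\}$ put
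\[
f_j^p=\pl\phi_j^{p,q}/\pl\phi_j^{p_0,q}\in\mathcal M_j .
\]
We have $f_j^p\circ R_j=\overline{f_j^p}$. This function has poles at $p$ and $R_jp$, and its other poles lie in the finite zero set $S_j$ of $\pl\phi_j^{p_0,q}$.

These functions generate $\mathcal M_j$. To see this, let $\pi$ be the covering associated with the field they generate, and fix one generator $f$. Choose $p\in U$ such that $f(p)$ is finite and not real, and the fibre of $\pi$ through $p$ is unramified and misses $S_j$. Every point of this fibre is a pole of $f_j^p$, so the fibre is contained in $\{p,R_jp\}$. Since $f(R_jp)\ne f(p)$, the degree of $\pi$ is one.

By Lemma \ref{bipolar}, $f_1^p=f_2^p$ in $U$. So $\mathcal M_1$ and $\mathcal M_2$ have the same restriction to $U$, and there is a biholomorphism $F:N_1^D\to N_2^D$ with $f_2^p\circ F=f_1^p$ for all $p$. Meromorphic functions separate points, so $F|_U=\mathrm{Id}$. The holomorphic map $R_2FR_1$ acts on the generators in the same way, and therefore equals $F$. Hence $F$ maps $\pl N_1$ onto $\pl N_2$, and it maps the half $N_1$ containing $U$ onto $N_2$. \qed

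\section{Construction of CGO with Runge Phases}

This section proves Proposition \ref{ratio}. Fix $x$ and a smooth embedded arc in $N^\circ\setminus\bar B$ joining a point of $U$ to $x$.

\subsection{Frames with a Common Source}

\begin{lemma}\label{common}
There is a matrix valued $\ff\in C_c^\infty(B)$ such that $G_j\ff$ is a frame for $L_j$ near the arc, for both $j=1$ and $j=2$.
\end{lemma}

\begin{proof}
Divide the arc into finitely many closed subarcs, near each of which $L_1$ and $L_2$ have frames. For one such frame $\gamma^0$ of $L_j$, and $y$ on the subarc, put
\[
T_y\ff=\big((\gamma^0)^{-1}G_j\ff\big)(y)\in\C^{m\times m}.
\]
By Lemmas \ref{runge} and \ref{reg}, $T_y$ is onto. By compactness there is a finite dimensional space $\mathcal F$ of sources on which all these maps are onto. The map $y\mapsto T_y|_{\mathcal F}$ is of class $C^{3/5}$.

In a bounded set of complex matrices, those within distance $\delta$ of a singular matrix have measure $O(\delta^2)$, because one column is then within $\sqrt m\,\delta$ of the span of the others. The same bound holds, uniformly in $y$, for their preimage under $T_y$ in the unit ball of $\mathcal F$.

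Place $n$ equally spaced points on the subarc. If $\ff$ is in the unit ball and some $T_y\ff$ is singular, then at one of these points $T_y\ff$ is within $Cn^{-3/5}$ of a singular matrix. The set of such $\ff$ has measure $O(n\cdot n^{-6/5})$ for every $n$, so it is a null set. By Lemma \ref{reg}(ii), almost every $\ff\in\mathcal F$ has the required property.
\end{proof}

Put $\gamma_j=G_j\ff$. Let $D$ be a simply connected neighbourhood of the arc, relatively compact in the part of $N^\circ\setminus\bar B$ where both $\gamma_j$ are frames. Take it so thin that the $L^2(D)$ norms of $A_j$ and $Z_j$ are small. These norms are conformally invariant. We identify $D$ conformally with $\D$ in such a way that $D_{2r}\subset U$ for some $0<r<\frac12$. By \eqref{green}, $\gamma_1=\gamma_2$ and $P_1=P_2$ on $D_{2r}$.

\subsection{Solvability of the System}
The rest of the surface enters only through the spaces
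\[
\WW_j=\{\eta+\nabla^{\gamma_j}G_jh\mid\eta\in W_c^{1,3/2}(\D),\ h\in L_c^{3/2}(\D)\}\subset W^{1,3/2}_\loc(\D).
\]
For $\xi=(\xi',\xi'')\in L_c^{3/2}(\D;\C^{2m})$ put $\ell_j(\xi)=\int\gamma_j^{-1}(\xi'-\xi'')\in\C^m$.

\begin{lemma}\label{solve}
The map $P_j:\WW_j\to\ker\ell_j$ is bijective. If $\xi\in\ker\ell_j$ is supported in $K=\bar D_s$, $s<1$, then $\|P_j^{-1}\xi\|_{L^6(K)}\le C_K\|\xi\|_{3/2}$. If $\xi\in\ker\ell_1$ is supported in $\bar D_r$, then $\xi\in\ker\ell_2$ and $P_1^{-1}\xi=P_2^{-1}\xi$ on $D_{2r}$.
\end{lemma}

\begin{proof}
Drop the index $j$. Formulas \eqref{sumdiff} and \eqref{dirac} show that $P\WW\subset\ker\ell$.

Suppose $P(\eta+\nabla^\gamma Gh)=0$. Then $\gamma^{-1}\eta$ is closed and compactly supported, so it equals $dw$ with $w\in W^{1,5}_c(\D)$. The function $u=\gamma w+Gh$ belongs to $\HH_0(N)$ and solves $Lu=0$ by \eqref{factor}. So $u=0$, and $\eta+\nabla^\gamma Gh=\nabla^\gamma u=0$. This proves injectivity.

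Let $\xi\in\ker\ell$ be supported in $K$. Since the coefficients of $P$ are small in $L^2$, the Cauchy transforms and a Neumann series give $\eta_0\in W^{1,3/2}(\D)$ with $P\eta_0=\xi$. By \eqref{sumdiff}, the form $\gamma^{-1}\eta_0$ is closed on the annulus $\D\setminus K$. Its period vanishes because $\ell(\xi)=0$. So it equals $dw$ there, with $w\in W^{1,5}_\loc$.

Take $\chi\in C_c^\infty(\D)$ equal to $1$ near $K$. Normalize $w$ to have mean zero on a compact annulus containing $\supp d\chi$, and put
\[
\eta=\chi\eta_0+\gamma w\,d\chi\in W_c^{1,3/2}(\D).
\]
Near $K$ we have $P\eta=\xi$, and off $K$ the form $\gamma^{-1}\eta=d(\chi w)$ is closed. Hence $P\eta=\xi+\frac14(h,h)$ for some $h\in L^{3/2}$ supported in $\supp\chi$. By \eqref{dirac}, $P(\eta+\nabla^\gamma Gh)=\xi$. Each step is bounded, the last one by Lemma \ref{reg}.

If $\xi$ is supported in $\bar D_r$, carry out this construction in $D_{2r}$ in place of $\D$. It gives the same $\eta$ and $h$ for $j=1,2$. By \eqref{green} and density, $G_1h=G_2h$ in $U$.
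\end{proof}

\subsection{Conjugation of the System}
Fix $f\in C_c^\infty(B)$ and put
\[
w_j=\gamma_j^{-1}G_jf,\qquad \omega_j^0=\gamma_j\,dw_j=(a_j,b_j).
\]
Then $P_j\omega_j^0=0$ in $\D$, and $\omega_1^0=\omega_2^0$ in $D_{2r}$. Fix $2r<s'<s<1$ and let $K=\bar D_s$. Take $\rho\in C_c^\infty(D_r)$ with integral one. For $c\in\C^m$ put $\sigma c=(\rho\gamma_1c,0)$, so that $\ell_j(\sigma c)=c$ for both $j$.

Let $Q$ be a $2m\times2m$ matrix function supported in $K$, with $\|Q\|_2$ small. Then the problem
\begin{equation}\label{pert}
(P_j+Q)\omega=\sigma c,\qquad \omega\in\omega_j^0+\WW_j,\quad c\in\C^m,
\end{equation}
has exactly one solution. Indeed, by Lemma \ref{solve} it is equivalent to
\[
c=\ell_j(Q\omega),\qquad \omega=\omega_j^0+P_j^{-1}\big(\sigma\ell_j(Q\omega)-Q\omega\big),
\]
and the second equation is solved by contraction in $L^6(K)$. Denote the constant by $c_j(Q)$. It is continuous in $Q\in L^2$ near zero, and
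\begin{equation}\label{lin}
c_j(Q)=\ell_j(Q\omega_j^0)+O(\|Q\|_2^2).
\end{equation}

For $\Phi\in C_c^\infty(D_s)$ put $E=\diag(e^\Phi,e^{\bar\Phi})$ and
\[
Q_j^\Phi=\begin{pmatrix}\mathbf 1_{\D\setminus D_r}\,\pl_{\bar z}\Phi&(e^{-2i\im\Phi}-1)Z_{j,z}\\(e^{2i\im\Phi}-1)Z_{j,\bar z}&\mathbf 1_{\D\setminus D_r}\,\pl_z\bar\Phi\end{pmatrix}.
\]
Outside $\bar D_r$ we have $P_j+Q_j^\Phi=E^{-1}P_jE$. On $D_{2r}$ the operator $P_j+Q_j^\Phi$ does not depend on $j$.

\begin{lemma}\label{conj}
If $Q_1^\Phi$ and $Q_2^\Phi$ lie in the $L^2$ ball on which $c_1$ and $c_2$ are defined, then $c_1(Q_1^\Phi)=c_2(Q_2^\Phi)$.
\end{lemma}

\begin{proof}
Since $E^{\pm1}-I$ are smooth and compactly supported, $E^{\pm1}$ preserve $\omega_j^0+\WW_j$. Let $(\omega_1,c)$ solve \eqref{pert} with $j=1$ and $Q=Q_1^\Phi$. Then $\xi=P_1(E\omega_1)$ is supported in $\bar D_r$, and $E\omega_1=\omega_1^0+P_1^{-1}\xi$. Put
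\[
\omega_2=E^{-1}(\omega_2^0+P_2^{-1}\xi)\in\omega_2^0+\WW_2 .
\]
By Lemma \ref{solve}, $\omega_2=\omega_1$ on $D_{2r}$, so $(P_2+Q_2^\Phi)\omega_2=\sigma c$ there. Outside $\bar D_r$ both sides of this equation vanish. Thus $(\omega_2,c)$ solves \eqref{pert} with $j=2$ and $Q=Q_2^\Phi$.
\end{proof}

\subsection{Choice of the Phase}

\begin{lemma}\label{phase}
Let $\theta\in C_c^\infty(D_{s'}\setminus\bar D_r)$ be real. There are $\Phi_n\in C_c^\infty(D_s)$ such that $\Phi_n\to i\theta$ in measure and $\pl_{\bar z}\Phi_n\to0$ uniformly on $\D\setminus D_r$.
\end{lemma}

\begin{proof}
Choose finitely many disjoint closed squares in $D_{s'}\setminus\{0\}$, of diameter less than $1/n$, which cover $D_{s'}$ up to measure $1/n$. Let $K_n$ be their union with the annulus $\{s'\le|z|\le s\}$. The complement of $K_n$ in the Riemann sphere has two components, one containing $0$ and the other $\infty$.

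By Runge's theorem there is a Laurent polynomial $p_n$ with $|p_n|\le1/n$ on the annulus and $|p_n-i\theta(z_0)|\le1/n$ on each square, where $z_0$ is the centre of the square. Put $\Phi_n=\chi p_n$, where $\chi\in C_c^\infty(D_s\setminus\{0\})$ is fixed and equals $1$ on $\{r\le|z|\le s'\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ratio}]
Let $\theta$ and $\Phi_n$ be as in Lemma \ref{phase}, and let $t$ be real and small. By dominated convergence, $Q_j^{t\Phi_n}$ tends in $L^2$ to
\[
Q_j(t)=\begin{pmatrix}0&(e^{-2it\theta}-1)Z_{j,z}\\(e^{2it\theta}-1)Z_{j,\bar z}&0\end{pmatrix}.
\]
Lemma \ref{conj} applies for large $n$, and continuity gives $c_1(Q_1(t))=c_2(Q_2(t))$. By \eqref{lin} and \eqref{lap},
\[
c_j(Q_j(t))=-2it\int\theta\,\gamma_j^{-1}(Z_{j,z}b_j+Z_{j,\bar z}a_j)+O(t^2)=\frac{it}2\int\theta\,\Delta w_j+O(t^2).
\]
Since $s'$ and $\theta$ are arbitrary, $\Delta(w_1-w_2)=0$ in $\D\setminus\bar D_r$. Also $w_1=w_2$ in $D_{2r}$. So $w_1-w_2$ is harmonic in $\D$ and vanishes on an open set, hence everywhere.
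\end{proof}

\section{Recovery of Coefficients}

We first complete the proof of Theorem \ref{aux}. Pulling back by the map of Proposition \ref{conformal}, we may assume that $N_1=N_2=N$, with the same metric. Fix a disc $B\Subset U$.

\subsection{Recovering the Connection}
Let $D,\gamma_1,\gamma_2$ be as in Proposition \ref{ratio}, and put
\[
T=(\gamma_1^{-1}\nabla_1\gamma_1-\gamma_2^{-1}\nabla_2\gamma_2)\gamma_1^{-1}.
\]
By that proposition and \eqref{lap}, $T\cdot\omega=0$ almost everywhere in $D$ whenever $\omega=\nabla^{\gamma_1}G_1f$ with $f\in C_c^\infty(B)$. By Lemmas \ref{runge} and \ref{reg} and the remark after \eqref{lap}, the same holds in any disc $D'\subset D$ for every solution of $P_1\omega=0$ in $D'$.

On a small disc $D'$, a Neumann series gives a $2m\times2m$ matrix $\Omega$ with $P_1\Omega=0$ and
\[
\|\Omega-I\|_{L^6(D')}\le C\big(\|A_1\|_{L^2(D')}+\|Z_1\|_{L^2(D')}\big)|D'|^{1/6}.
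\]
At almost every point where $T\ne0$, the matrix $\Omega$ is singular, so $|\Omega-I|\ge1$. The set $\{T\ne0\}$ therefore has density zero at every point of $D$, and is a null set. For $\Theta=\gamma_2\gamma_1^{-1}\in W^{1,15/8}_\loc$ we conclude that
\begin{equation}\label{theta}
d\Theta=\Theta A_1-A_2\Theta,\qquad G_2f=\Theta G_1f\quad\text{for all }f\in C_c^\infty(B).
\end{equation}

Near every point of $N^\circ\setminus\bar B$ some $G_1\ff$ is a frame, so the second identity determines $\Theta$. The local definitions thus agree, and $\Theta=I$ on $U\setminus\bar B$ by \eqref{green}. Put $\Theta=I$ on $\bar B$. Then \eqref{theta} holds on all of $N^\circ$.

The matrix $H=\Theta^*\Theta-I$ satisfies $dH=HA_1-A_1H$, so $|H|$ is constant. It vanishes on $U$. Hence $\Theta$ is unitary, and \eqref{theta} gives $\Theta\in H^1(N)$.

\subsection{Recovering the Potential}
Multiplication by $\Theta$ preserves $H^1\cap L^\infty$, and $\nabla_2\Theta=\Theta\nabla_1$. For $u=G_1f$ with $f\in C_c^\infty(B)$, and $\varphi\in C_c^\infty(N^\circ\setminus\bar B)$, we get
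\[
0=\q_2(\Theta u,\Theta\varphi)-\q_1(u,\varphi)=\int\cjg(\Theta^{-1}V_2\Theta-V_1)u,\varphi\cjd .
\]
Taking for $u$ the columns of a frame gives $V_1=\Theta^{-1}V_2\Theta$ off $\bar B$. On $U$ both potentials vanish. This proves Theorem \ref{aux}. \qed

\subsection{Proof of Theorem \ref{main}}\label{sec:end}
Let $\Sigma'$ be a finite union of open arcs whose closures are disjoint arcs in $\Sigma$. Let $\beta\ge0$ be a smooth function on $\Sigma$ which is positive exactly on $\Sigma'$. Using collars, attach to both surfaces the closure of
\[
O=\{(s,t)\mid s\in\Sigma',\ 0<t<\beta(s)\},
\]
with the metric $ds^2+dt^2$ and with $A=V=0$. This gives smooth surfaces $N_j$ with measurable metrics.

By the measurable Riemann mapping theorem \cite{AIM}, applied after reflection at boundary points, isothermal coordinates make $N_j$ a bordered Riemann surface. The changes of coordinates are quasiconformal. They therefore preserve null sets, $L^2$ forms and $H_0^1\cap L^\infty$. They are H\"older continuous in both directions, so they also preserve \eqref{kato} for the density $V_0\,dv_g$. Since $\HH_0$ is the completion of $H^1_0\cap L^\infty$ in the invariant norm $\|\nabla u\|_2+\|V_+^{1/2}u\|_2$, neither $\HH_0$ nor $\q$ changes. The preceding sections thus apply to $N_j$.

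Next we make both operators invertible by adding the same smooth matrix potential $V'$, supported in a small disc $B_0\Subset O$. Suppose that $L_j+V'$ has a kernel. Take non-zero $u$ in the kernel and non-zero $v$ in the kernel of the adjoint. Both are smooth in $B_0$, and by unique continuation each is non-zero on a dense open subset. So $\int\cjg V''u,v\cjd\ne0$ for some $V''\in C_c^\infty(B_0)$. The finite dimensional reduction of $L_j+V'+tV''$, from kernel to cokernel, then has non-zero derivative at $t=0$. Hence the dimension of the kernel drops for small $t\ne0$. Invertibility therefore holds for an open dense set of $V'$, and one choice serves for both $j$.

We claim that
\begin{equation}\label{greenO}
G_1f=G_2f\ \text{ in }O\quad\text{for all }f\in C_c^\infty(O).
\end{equation}
The restriction of $u_1=G_1f$ to $M_1$ is a solution whose trace is supported in $\overline{\Sigma'}$. By hypothesis there is a solution $u_2$ on $M_2$ with the same Cauchy data. Extend it by $u_1$ on $O$. The traces match, so $u_2\in\HH_0(N_2)$. Given $\varphi_2\in C_c^\infty(N_2^\circ)$, in the original smooth structure, choose $\varphi_1\in C_c^\infty(N_1^\circ)$ equal to it on $O$. The Neumann data match, so $\q_2(u_2,\varphi_2)=\q_1(u_1,\varphi_1)=\int\cjg f,\varphi_2\cjd$. Hence $u_2=G_2f$, which proves \eqref{greenO}.

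Take a disc $U\Subset O\setminus\bar B_0$, and orient $N_1$ and $N_2$ so that they agree on $U$. Theorem \ref{aux} gives $F$ and $\Theta$. By \eqref{theta} and \eqref{greenO}, every $u=G_2f$ with $f\in C_c^\infty(B)$ satisfies
\[
u\circ F=\Theta u\quad\text{in }O .
\]
Suppose that $F(x)\ne x$ for some $x\in O$. Then neither point lies in $U$. By Lemma \ref{runge}, such functions $u$ approximate a column of a frame near $x$ and zero near $F(x)$. This contradicts $|u\circ F|=|u|$. So $F=\mathrm{Id}$ on $O$, and the same lemma gives $\Theta=I$ on $O$.

It follows that $F$ maps $M_1$ onto $M_2$, and that $(F,\Theta)$ satisfies \eqref{equiv} and is the identity on $\Sigma'$. Such a pair is determined by being the identity on one arc. For $F$, this holds because a conformal self-map of a bordered Riemann surface which fixes a boundary arc is the identity, by Schwarz reflection. For $\Theta$, the difference of two choices has constant norm by \eqref{equiv}, and has zero trace on the arc.

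Finally, let $\Sigma'$ range over the sets containing a fixed small arc. These sets cover $\Sigma$ and all give the same pair, so $F|_\Sigma=\mathrm{Id}$ and $\Theta|_\Sigma=I$. The last assertion of the theorem follows from the same uniqueness of $F$. \qed

\section{Counterexamples Below the Critical Regularity}

We prove Theorem \ref{sharp}. In both cases $V_2=V_1+\chi$, where $0\le\chi\in C_c^\infty(D_{1/4})$ is not zero. We show that every solution of either equation vanishes in $D_{1/4}$. The two equations then have the same solutions and the same Cauchy data, although $V_1\ne V_2$.

\subsection{A Singular Connection}
Let $V_1=0$. In polar coordinates let $A=i|r-\frac12|^{-1/2}d\theta$ for $\frac14<r<\frac34$, and $A=0$ elsewhere. Then $A\in L^{2,\infty}$.

If $u\in\HH$, each angular Fourier coefficient $u_k$ is of class $H^1$ near $r=\frac12$, and $(k+|r-\frac12|^{-1/2})u_k$ is square integrable there. So $u_k(\frac12)=0$ for all $k$, and $\mathbf 1_{D_{1/2}}u\in\HH_0$. If $u$ is a solution, testing against this function gives $\nabla u=0$ in $D_{1/2}$. Hence $|u|$ is constant there, and the constant is zero.

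\subsection{A Singular Potential}
Let $A=0$. Take a Whitney decomposition of $\Omega=\{\frac14<|z|<\frac12\}$ into squares $Q_n$, with centres $x_n$ and inscribed discs $B_n$. Choose $T_n\ge2^n$ such that $e^{-T_n}$ is smaller than the radius of $B_n$. Put
\[
V_1(x)=-\frac1{|x-x_n|^2\log^2|x-x_n|}\quad\text{for }|x-x_n|<e^{-T_n},
\]
and $V_1=0$ elsewhere. For $0\le a<1$,
\[
\int|V_1|\log^a(2+|V_1|)\le C\sum_n\int_{T_n}^\infty t^{a-2}\,dt<\infty .
\]

Let $u\in\HH\subset H^1$ be a solution, and let $y(t)$ be its mean on the circle $|x-x_n|=e^{-t}$ in $B_n$. Then $y''+t^{-2}\mathbf 1_{t>T_n}y=0$ and $\int|y'|^2dt<\infty$. For $t>T_n$ the solutions of this equation are the combinations of $t^{(1\pm i\sqrt3)/2}$, and only the zero combination has finite energy. So $y=0$, and $u$ has mean zero on $B_n$.

Poincar\'e's inequality gives $\int_{Q_n}|u|^2\le C(\operatorname{diam}Q_n)^2\int_{Q_n}|du|^2$. Summing over $n$, we find $u/\operatorname{dist}(\cdot,\pl\Omega)\in L^2(\Omega)$. Hence $u$ has zero trace on $|z|=\frac14$. Testing the equation against $\mathbf 1_{D_{1/4}}u$ gives $u=0$ in $D_{1/4}$. \qed

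\end{document}
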